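\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Id}{\mathbf{I}_d}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{The Koml\'os--Major--Tusn\'ady approximation\\ for martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
Let $S_n$ be a real martingale with bounded differences and let $V_n$ be the sum of its conditional variances. We construct a Brownian motion $W$ such that
\[
S_n=W(V_n)+O(\log V_n)\qquad\text{almost surely on }\{V_n\to\infty\}.
\]
This is the optimal rate known for independent summands, whereas the Skorokhod embedding gives about $n^{1/4}$. For arbitrary square integrable differences $\xi_k$ we obtain
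$\E\sup_n|S_n-W(V_n)|^p\le C_p\sum_k\E|\xi_k|^p$ for every $p>2$.
Both results hold in $\R^d$ when the conditional covariances are scalar matrices. For almost Gaussian differences the constant in front of the logarithm is small, with no smoothness assumption. As a consequence, the Euler scheme of a one-dimensional elliptic diffusion converges at the rate $n^{-1}\log n$ in the Wasserstein distance on path space.

\section{Introduction}\label{s1}

This paper extends the strong approximation theorems of Koml\'os, Major and Tusn\'ady (KMT) and of Sakhanenko from independent summands to martingale differences. The rates are those of the independent case. No mixing, stationarity or Markov property is assumed.

We write $|\cdot|$ for the Euclidean norm in $\R^d$ or $\mathbf C^d$, $z\cdot x=\sum z_jx_j$, and $\|\cdot\|_p$ for the $L^p$ norm of a random vector. Brownian motions are standard and $d$-dimensional. Unless stated otherwise, $c,C,C_0,C_1,\dots$ are positive constants depending only on $d$ and on the exponents ($p$, $q$ or $N$) under consideration. Constants without an index may change from line to line.

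The distributions of the summands will be described by the classes $\A_d(\tau)$, $\tau>0$, of Zaitsev (1986). A distribution $F$ on $\R^d$ with covariance operator $\mathbf D$ belongs to $\A_d(\tau)$ if
\[
\varphi(z)=\log\int e^{z\cdot x}\,F(dx),\qquad \varphi(0)=0,
\]
exists and is analytic in the ball $|z|<1/\tau$ of $\mathbf C^d$, and its directional derivatives there satisfy
\begin{equation}\label{class}
|d_ud_w^2\varphi(z)|\le\tau\,|u|\,(\mathbf Dw\cdot w),\qquad u,w\in\R^d .
\end{equation}
Multiplying a random vector by $\lambda>0$ multiplies $\tau$ by $\lambda$. Gaussian laws belong to all of these classes, and a small $\tau$ means that $F$ is almost Gaussian. If $F$ has mean zero and covariance $v\Id$, then Sakhanenko's condition
\begin{equation}\label{sakh}
\int|x|^3e^{|x|/\tau}F(dx)\le\tau v
\end{equation}
implies $F\in\A_d(C\tau)$. Indeed, it gives $v\le\tau^2$, and for $|z|\le c/\tau$ the Laplace transform is within $1/2$ of $1$, while its derivatives of orders one, two and three are $O(v/\tau)$, $O(v)$ and $O(\tau v)$. In particular, such an $F$ is in $\A_d(C\tau)$ if it is concentrated on the ball of radius $\tau$.

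Throughout, $\xi_1,\xi_2,\dots$ are square integrable random vectors in $\R^d$, adapted to a filtration $(\F_k)_{k\ge0}$, with
\begin{equation}\label{mart}
\E(\xi_k\mid\F_{k-1})=0,\qquad
\E(\xi_k\xi_k^{\top}\mid\F_{k-1})=v_k\Id .
\end{equation}
The $v_k\ge0$ may be random. Thus for $d=1$ the second condition is only a definition. Let $F_k$ be the conditional distribution of $\xi_k$ given $\F_{k-1}$, and put
\[
S_n=\xi_1+\dots+\xi_n,\qquad V_n=v_1+\dots+v_n,\qquad S_0=0,\quad V_0=0.
\]
We look for a Brownian motion $W$, on an extension of the probability space, which makes
\[
\Delta_n=\max_{k\le n}|S_k-W(V_k)|,\qquad
\Delta(T)=\sup_{k:\,V_k\le T}|S_k-W(V_k)|
\]
small.

The problem goes back to Strassen (1967), who treated independent summands and martingales together by the Skorokhod embedding. For bounded differences this method gives an error $O(n^{1/4}(\log n)^{1/2}(\log\log n)^{1/4})$, and Kiefer (1969) showed that it cannot do better. For i.i.d.\ summands, KMT (1975, 1976) and Major (1976) found the optimal rates: $O(\log n)$ under an exponential moment and $o(n^{1/p})$ under a moment of order $p>2$. Sakhanenko (1984, 1985, 2006) proved the corresponding inequalities for non-identically distributed summands. Multidimensional versions are due to Einmahl (1989), Zaitsev (1998) and G\"otze and Zaitsev (2008). The starting point of the present work is the paper of G\"otze and Zaitsev (2001). For independent vectors with unit covariance and distributions in $\A_d(\tau)$ with small $\tau$, they obtained an error of order $\tau\log n$ under additional smoothness conditions, and asked whether these conditions are needed.

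Under dependence, rates better than $n^{1/4}$ have been obtained for processes that can be reduced to independent blocks. Examples are Bernoulli shifts (Berkes, Liu and Wu 2014), geometrically ergodic Markov chains (Merlev\`ede and Rio 2015) and nonuniformly expanding maps (Cuny, Dedecker, Korepanov and Merlev\`ede 2020). A martingale need not forget any part of its past, so no such reduction is available. As far as we know, the exponent $1/4$ has not been improved for general martingales, even when $d=1$, $v_k=1$ and the differences are bounded. The next two theorems show that independence can be dropped at no cost in the rate.

\begin{theorem}\label{t1}
Suppose that $F_k\in\A_d(\tau)$ almost surely for all $k$. Then there is a Brownian motion $W$ such that
\begin{equation}\label{exp}
\E\exp\bigl(c\,\Delta(T)/\tau\bigr)\le2+T/\tau^2\qquad\text{for all }T\ge0,
\end{equation}
where $c>0$ depends only on $d$.
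\end{theorem}

By \eqref{sakh}, this covers bounded differences. It also covers differences whose conditional exponential moments are bounded and whose conditional variances are bounded away from zero. The second theorem needs nothing beyond \eqref{mart}.

\begin{theorem}\label{t2}
There is a Brownian motion $W$ such that, for all $q\ge2$, $y>0$ and $n\ge1$,
\begin{equation}\label{trunc}
\PP\{\Delta_n>y\}\le C(d,q)\sum_{k=1}^n
\E\min\Bigl\{\frac{|\xi_k|^2}{y^2},\frac{|\xi_k|^q}{y^q}\Bigr\}.
\end{equation}
Consequently, for all $p>2$ and $n\ge1$,
\begin{equation}\label{Lp}
\E\Delta_n^p\le C(d,p)\sum_{k=1}^n\E|\xi_k|^p .
\end{equation}
\end{theorem}

Each theorem provides one coupling for the whole sequence, so almost sure rates follow.

\begin{theorem}\label{t3}
{\rm a)} With $W$ as in Theorem \ref{t1}, almost surely on $\{V_n\to\infty\}$,
\[
\limsup_{n\to\infty}\frac{|S_n-W(V_n)|}{\log V_n}\le C\tau .
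\]
{\rm b)} If the $|\xi_k|$ are identically distributed and $\E|\xi_1|^p<\infty$ for some $p>2$, then, with $W$ as in Theorem \ref{t2},
\[
S_n=W(V_n)+o(n^{1/p})\qquad\text{almost surely.}
\]
\end{theorem}

Neither rate can be improved, even for i.i.d.\ summands; see B\'artfai (1966) and Breiman (1967). When $v_k=1$ and the differences are bounded, \eqref{exp} also gives the rate $n^{-1/2}\log n$ for the Prokhorov distance in the functional central limit theorem. The known bounds for martingales are of order $n^{-1/4}$ up to logarithms; see Courbot (1999). The rate $n^{-1/2}\log n$ was known for the distribution function of the single sum $S_n$ (Bolthausen 1982).

\begin{remark}\rm
For $v_k=1$, Theorem \ref{t1} gives an error of order $\tau\log(2+n/\tau^2)$. In a fixed dimension, therefore, the almost sure bound of G\"otze and Zaitsev (2001, Theorem 1.4) needs neither smoothness nor independence. The same holds for their Assertion A when $\tau\ge1/n$. We do not recover their explicit dependence on $d$, and their bound is sharper when $\log(1/\tau)$ is much larger than $\log n$.
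\end{remark}

Dependent almost Gaussian steps arise when a diffusion is discretized. Let $X$ solve the scalar equation
\[
dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_t,\qquad X_0=x_0 .
\]
Its Euler scheme with grid $t_k=k/n$, driven by a Brownian motion $\overline W$, is defined by $Y_0=x_0$ and
\[
Y_t=Y_{t_k}+b(Y_{t_k})(t-t_k)+\sigma(Y_{t_k})(\overline W_t-\overline W_{t_k}),
\qquad t_k\le t\le t_{k+1}.
\]

\begin{theorem}\label{t4}
Let $b,\sigma\in C^3(\R)$ be bounded together with their first three derivatives, and let $\inf\sigma>0$. For each $n\ge2$ one can couple $X$ and $Y$ so that
\[
\Bigl\|\sup_{0\le t\le1}|X_t-Y_t|\Bigr\|_p\le C(b,\sigma,p)\,\frac{\log n}{n}
\qquad\text{for all }p\ge1 .
\]
\end{theorem}

The choice $W=\overline W$ gives only $n^{-1/2}$. Alfonsi, Jourdain and Kohatsu-Higa (2014) obtained $n^{-2/3+\eps}$, and Cl\'ement and Gloter (2017) obtained $n^{-1}\log n$ for a linear diffusion coefficient.

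Our construction does not use the dyadic scheme. The martingale is continued by a Brownian path, and its steps are absorbed into that path one at a time, starting from the last. Absorbing a step of variance $v$ moves the path, at a time $t$ later, by about $\tau v/t$. These displacements add up to a harmonic sum, which is the logarithm in the KMT theorem. This is a pathwise form of Lindeberg's method as applied to martingales by Bolthausen (1982). The map which absorbs one step is the innovation transformation of filtering theory (Fujisaki, Kallianpur and Kunita 1972) in inverted time. It is closely related to the drift of F\"ollmer (1985), which Eldan, Mikulincer and Zhai (2020) used in the central limit theorem.

Section \ref{s2} describes the construction and states its properties as Theorem \ref{main}. That theorem is proved in Section \ref{s3}. Theorems \ref{t1}--\ref{t4} are deduced from it in Section \ref{s4}. No earlier strong approximation theorem is used.

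\section{The main result}\label{s2}

\noindent{\bf One step.}
Let $F$ be a distribution with mean zero and covariance $v\Id$, $v>0$. Let $\xi$ have distribution $F$, and let $B$ be an independent Brownian motion. Fix one of the two functions
\[
\ell(x)\equiv0\qquad\text{or}\qquad\ell(x)=|x|^2,
\]
and put $f_x(t)=x\min\{1,t/\ell(x)\}$, with $f_x\equiv x$ if $\ell(x)=0$. Thus $f_x$ spreads a step $x$ over a time $\ell(x)$. Define
\[
Z_t=f_\xi(t)+B_{t-v}\quad(t\ge v),\qquad
\alpha_t=\xi\,\one\{\ell(\xi)<t\}-\frac{v\,B_{t-v}}{t-v}\quad(t>v),
\]
and
\begin{equation}\label{aD}
a_t=\E(\alpha_t\mid Z_s,\ s\ge t),\qquad
D_t=t\int_t^\infty a_s\,\frac{ds}{s^2}.
\end{equation}
Since $\E|\alpha_s|\le\E|\xi|+v\sqrt{d/(s-v)}$, the integral converges absolutely almost surely, and $D$ is continuous on $[v,\infty)$.

We always use the following version of $a_t$. For $t>v$ write $r=t-v$ and
\[
[f,g]_t=\frac{f(t)\cdot g(t)}{r}+\int_t^\infty f'(s)\cdot dg(s),\qquad
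L_x=\exp\bigl([f_x,Z]_t-\tfrac12[f_x,f_x]_t\bigr).
\]
For $f=f_x$ the integral is elementary, because $f_x'$ is a step function with bounded support. By the Cameron--Martin formula, $L_x$ is the likelihood of the observation $(Z_s)_{s\ge t}$ given $\xi=x$. Bayes' formula gives
\begin{equation}\label{bayes}
a_t=\frac{\displaystyle\int\Bigl(x\,\one\{\ell(x)<t\}-\frac vr\bigl(Z_t-f_x(t)\bigr)\Bigr)L_x\,F(dx)}
{\displaystyle\int L_x\,F(dx)} .
\end{equation}
This expression is jointly measurable in $F$, $t$ and $Z$.

\begin{lemma}\label{innov}
The process $(Z_t-D_t)_{t\ge v}$ has the distribution of a Brownian motion restricted to $[v,\infty)$.
\end{lemma}

\begin{proof}
For $0<u\le1/v$ put $Y_u=uZ_{1/u}$ and $b_u=uB_{1/u-v}$, and let $Y_0=b_0=0$. For $u\le u'$ the covariance of $b_u$ and $b_{u'}$ is $u(1-vu')\Id$. So $b$ is a Brownian bridge on $[0,1/v]$, independent of $\xi$. Hence
\[
\beta_u=b_u+\int_0^u\frac{b_w\,dw}{1/v-w}
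\]
is a Brownian motion in the filtration generated by $\xi$ and $b$. With $t=1/w$, the integrand equals $vB_{t-v}/(t-v)$. Since $Y_u=\xi\min\{u,1/\ell(\xi)\}+b_u$, it follows that
\[
Y_u=\beta_u+\int_0^u\alpha_{1/w}\,dw .
\]
Consider
\[
\widetilde\beta_u=Y_u-\int_0^ua_{1/w}\,dw=\beta_u+\int_0^u(\alpha_{1/w}-a_{1/w})\,dw .
\]
The first expression shows that $\widetilde\beta$ is adapted to the filtration of $Y$. The second shows that it is a martingale in this filtration, because $a_{1/w}=\E(\alpha_{1/w}\mid Y_u,\ u\le w)$. It is continuous and has the same quadratic covariation as $\beta$. By L\'evy's theorem it is a Brownian motion on $[0,1/v]$. Finally, $t\widetilde\beta_{1/t}=Z_t-D_t$, and time inversion preserves Brownian motion.
\end{proof}

We complete $Z-D$ to a Brownian motion on $[0,\infty)$ by inserting an independent Brownian bridge on $[0,v]$. If $v=0$, then $\xi=0$, and we take $D=0$ and leave $B$ unchanged.

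\medskip
\noindent{\bf The backward scheme.}
Fix $n$. Take a Brownian motion $B^{(n)}$ and $n$ standard Brownian bridges, independent of each other and of $\F_n$. For $k=n,n-1,\dots,1$, apply the step above with
\[
F=F_k,\qquad \xi=\xi_k,\qquad B=B^{(k)}
\]
and the $k$th bridge. Call the resulting processes $Z^{(k)}$ and $D^{(k)}$, and let $B^{(k-1)}$ be the completion of $Z^{(k)}-D^{(k)}$. Then
\begin{equation}\label{indep}
B^{(k)}\text{ is a Brownian motion independent of }\F_k,\qquad 0\le k\le n .
\end{equation}
Indeed, suppose that this holds for some $k\ge1$. Conditionally on $\F_{k-1}$, the vector $\xi_k$, the process $B^{(k)}$ and the $k$th bridge are independent and have the required distributions. By Lemma \ref{innov}, the conditional distribution of $B^{(k-1)}$ given $\F_{k-1}$ is Wiener measure.

Set
\[
W=B^{(0)},\qquad P_k(t)=S_k+B^{(k)}_{t-V_k}\quad(t\ge V_k).
\]
Thus $P_0=W$ and $P_k(V_k)=S_k$. If $t\ge V_k$ and $u=t-V_{k-1}$, then
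\[
P_k(t)-P_{k-1}(t)=\xi_k+B^{(k)}_{u-v_k}-B^{(k-1)}_u=\xi_k-f_{\xi_k}(u)+D^{(k)}_u .
\]
Summing over $k$, we obtain for $m\le n$ and $t\ge V_m$
\begin{equation}\label{tel}
P_m(t)-W(t)=\sum_{k=1}^m\Bigl(\xi_k-f_{\xi_k}(t-V_{k-1})+D^{(k)}_{t-V_{k-1}}\Bigr).
\end{equation}
This identity holds for all such $t$ simultaneously, so it may be used at random times. In contrast to the Skorokhod embedding, $W$ on $[0,V_k]$ depends on later steps of the martingale.

\begin{theorem}\label{main}
Let $W$ be given by the backward scheme.

{\rm a)} Suppose that $\ell\equiv0$ and $F_k\in\A_d(1)$ almost surely for $k\le n$. There are $C$ and $L_0$, depending only on $d$, such that
\[
\PP\Bigl\{\max_{k\le n,\ V_k\le e^L}|S_k-W(V_k)|>CL\Bigr\}\le e^{-L}
\qquad\text{for all }L\ge L_0 .
\]

{\rm b)} Suppose that $\ell(x)=|x|^2$. Then, for all $m\le n$, $q\ge2$ and $y>0$,
\[
\PP\{\Delta_m>y\}\le C(d,q)\sum_{k=1}^m
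\E\min\Bigl\{\frac{|\xi_k|^2}{y^2},\frac{|\xi_k|^q}{y^q}\Bigr\}.
\]
\end{theorem}

\section{Proof of Theorem \ref{main}}\label{s3}

Lemmas \ref{saddle} and \ref{osc} are needed for part a), and Lemma \ref{spread} for part b).

When $\ell\equiv0$, formula \eqref{bayes} reads $a_t=a(t,Z_t)$, where
\begin{equation}\label{atx}
a(t,x)=\frac{\int\bigl(y\,\phi_r(x-y)+v\,\nabla\phi_r(x-y)\bigr)F(dy)}
{\int\phi_r(x-y)\,F(dy)}
\end{equation}
and $\phi_r$ is the centered Gaussian density with covariance $r\Id$, $r=t-v$.

\begin{lemma}\label{saddle}
There are constants $c_0,C_0$ with the following property. If $F\in\A_d(1)$, $r\ge C_0\log(2+v)$ and $|x|\le c_0t$, then
\[
|a(t,x)|\le C_0\,v\,\frac{t+|x|^2}{t^2}.
\]
\end{lemma}

\begin{proof}
Put $M(z)=\E e^{z\cdot\xi}$, which is defined for $|\operatorname{Re}z|<1$, and put $\Phi(z)=\varphi(z)+r\,z\cdot z/2$ for $|z|<1$. By \eqref{class} and polarization, the third partial derivatives of $\varphi$ are bounded by $Cv$ in the unit ball. Hence
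\begin{equation}\label{taylor}
|\nabla\varphi(z)-vz|\le Cv|z|^2,\qquad
\|\nabla^2\Phi(z)-t\Id\|\le Cv|z|,\qquad |z|<1 .
\end{equation}
Choose $\delta=\delta(d)\in(0,1/4)$ so that the second bound is at most $t/2$ for $|z|\le2\delta$, and let $c_0=\delta/2$. The map $\lambda\mapsto\lambda-(\nabla\Phi(\lambda)-x)/t$ is a contraction of the real ball of radius $2|x|/t\le\delta$ into itself. So there is $\lambda\in\R^d$ with
\[
\nabla\Phi(\lambda)=x,\qquad|\lambda|\le2|x|/t .
\]
Write $z=\lambda+i\theta$ and insert
$\phi_r(x-y)=(2\pi)^{-d}\int_{\R^d}e^{r z\cdot z/2-z\cdot(x-y)}d\theta$
into \eqref{atx}. After cancelling a constant factor we get
\begin{equation}\label{ratio}
a(t,x)=\frac{\int\bigl(\nabla M(z)-vzM(z)\bigr)\kappa(\theta)\,d\theta}{\int M(z)\,\kappa(\theta)\,d\theta},
\qquad
\kappa(\theta)=e^{r z\cdot z/2-i\theta\cdot x-\Phi(\lambda)} .
\end{equation}

Consider first $|\theta|\le\delta$. There $M(z)\kappa(\theta)=e^{-Q(\theta)}$, where
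\[
Q(\theta)=\int_0^1(1-s)\,\nabla^2\Phi(\lambda+is\theta)\theta\cdot\theta\,ds .
\]
With $Q_0(\theta)=\nabla^2\Phi(\lambda)\theta\cdot\theta/2$ we have
\[
\operatorname{Re}Q\ge t|\theta|^2/4,\qquad
t|\theta|^2/4\le Q_0\le t|\theta|^2,\qquad
|Q-Q_0|\le Ct|\theta|^3 .
\]
Thus $|e^{-Q}-e^{-Q_0}|\le Ct|\theta|^3e^{-t|\theta|^2/4}$. Since $t\ge C_0\log2$, for large $C_0$ the contribution of this region to the denominator of \eqref{ratio} has modulus at least $ct^{-d/2}$. By \eqref{taylor}, its contribution to the numerator is at most
\[
Cv\int(|\lambda|^2+|\theta|^2)\,e^{-t|\theta|^2/4}d\theta
\le Cv\,(|\lambda|^2+t^{-1})\,t^{-d/2}.
\]

For $|\theta|>\delta$ we use $|\kappa(\theta)|=e^{-r|\theta|^2/2}/M(\lambda)$, $|M(z)|\le M(\lambda)$ and
\[
|\nabla M(z)|\le|\nabla M(\lambda)|+|\theta|\,\E|\xi|^2e^{\lambda\cdot\xi}
\le Cv(1+v)(1+|\theta|)M(\lambda).
\]
The last inequality follows from \eqref{taylor}, since
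$\E|\xi|^2e^{\lambda\cdot\xi}=(\operatorname{tr}\nabla^2\varphi(\lambda)+|\nabla\varphi(\lambda)|^2)M(\lambda)$.
So this region contributes at most $Ce^{-cr}$ to the denominator and at most $Cv(1+v)e^{-cr}$ to the numerator. As $t\le(1+v)(1+r)$ and $r\ge C_0\log(2+v)$, the quantity $(1+v)t^{d/2+1}e^{-cr}$ is uniformly as small as we wish when $C_0$ is large. Therefore $|a(t,x)|\le Cv(|\lambda|^2+t^{-1})$, and the lemma follows.
\end{proof}

The next lemma bounds a sum of squares over all scales at once. A sum of this kind also controls the error of the dyadic scheme; compare G\"otze and Zaitsev (2001, (3.58)). Let $L\ge2$ and $T=e^L$. For integers $i,j\ge0$ put
\[
J_i(j)=\{t\ge0:|t-j|\le2^{i+2}\},\qquad
\omega_i(j)=\sup_{s,t\in J_i(j)}|W(s)-W(t)|,
\]
\[
w_i=\min\{1,2^{-i}T\},\qquad
H_j^2=\sum_{i\ge0}w_i\,2^{-i}\omega_i(j)^2 .
\]
Note that $\sum_iw_i\le CL$.

\begin{lemma}\label{osc}
There is a constant $C$ such that $\PP\{H_j^2>CL\}\le e^{-3L}$ for all $j$.
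\end{lemma}

\begin{proof}
By scaling, $\E H_j^2\le C\sum_i w_i\le CL$. The functional $H_j$ is a seminorm of the path, and is a countable supremum of continuous linear functionals. Let $h$ be a path with $h'\in L^2$. Let $b_l$ be the $L^2$ norm of $h'$ on $J_l(j)\setminus J_{l-1}(j)$, where $J_{-1}(j)=\varnothing$. For this path,
\[
2^{-i/2}\omega_i(j)\le\sqrt8\,\sum_{l\le i}2^{(l-i)/2}b_l .
\]
Young's convolution inequality gives $H_j(h)\le C\|h'\|_{L^2}$. By the Gaussian concentration inequality (Borell 1975), $\PP\{H_j>\E H_j+Cu\}\le e^{-u^2/2}$ for $u\ge0$. Take $u^2=6L$.
\end{proof}

\begin{lemma}\label{spread}
Let $\ell(x)=|x|^2$ and
\[
\rho(t)=\int|x|^2\min\{|x|/t,\ t^{-1/2}\}\,F(dx).
\]
Then, for all $N\ge1$ and $t\ge v$,
\[
\Bigl\|\sup_{t\le u\le2t}|D_u|\Bigr\|_N\le C(d,N)\,\rho(t).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{aN}
\|a_t\|_N\le C\rho(t)\qquad\text{for }t\ge2v .
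\end{equation}
In this proof $O(A)$ denotes a random quantity whose $L^N$ norm is at most $C(d,N)A$ for every $N$. Put $\eps_x=\min\{1,|x|/\sqrt t\}$, so that $\rho(t)=t^{-1/2}\int|x|^2\eps_xF(dx)$. Since $r\ge t/2$,
\[
|f_x(t)|\le\sqrt t\,\eps_x,\qquad[f_x,f_x]_t\le3\eps_x^2 .
\]
In particular $Z_t=O(\sqrt t)$. The variable $[f_x,Z]_t$ is the sum of a centered Gaussian variable with variance $[f_x,f_x]_t$ and of $[f_x,f_\xi]_t$. The latter is bounded by $3\eps_x$, by the Cauchy--Schwarz inequality. Hence $|\log L_x|\le C\eps_x(1+|g_x|)$ with $g_x$ standard normal. If $|x|^2<t$, then $\log L_x=x\cdot Z_t/r-|x|^2/(2r)$. It follows that
\begin{equation}\label{Lx}
\begin{gathered}
L_x^{-1}=O(1),\qquad L_x=1+O(\eps_x)\qquad\text{for all }x,\\
L_x=1+x\cdot Z_t/r+O(\eps_x^2)\qquad\text{for }|x|^2<t .
\end{gathered}
\end{equation}
We integrate these relations in $x$, using Minkowski's inequality. The reciprocal of the denominator in \eqref{bayes} is at most $\int L_x^{-1}F(dx)=O(1)$. Since $F$ has mean zero and covariance $v\Id$,
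\begin{align*}
\int_{|x|^2<t}xL_x\,F(dx)
&=\frac vrZ_t-\int_{|x|^2\ge t}x\Bigl(1+\frac{x\cdot Z_t}r\Bigr)F(dx)
+O\Bigl(\int_{|x|^2<t}\frac{|x|^3}t\,F(dx)\Bigr)\\
&=\frac vrZ_t+O(\rho(t)).
\end{align*}
Furthermore,
\[
\frac vr\int\bigl(Z_t-f_x(t)\bigr)L_x\,F(dx)
=\frac vrZ_t+O\Bigl(\frac v{\sqrt t}\int\eps_x\,F(dx)\Bigr).
\]
Both $|x|^2$ and $\eps_x$ are nondecreasing in $|x|$, so $v\int\eps_xF(dx)\le\int|x|^2\eps_xF(dx)$. The last error is therefore also $O(\rho(t))$. The terms $vZ_t/r$ cancel in the numerator of \eqref{bayes}, and \eqref{aN} follows.

Now
\[
\sup_{t\le u\le2t}|D_u|\le2t\int_t^\infty|a_s|\,\frac{ds}{s^2}.
\]
Since $\rho$ is nonincreasing, \eqref{aN} shows that the range $s\ge2v$ contributes $O(\rho(t))$. The range $s<2v$ is present only if $t<2v$. There we use
$\|a_s\|_N\le\|\alpha_s\|_N\le\sqrt s+Cv/\sqrt{s-v}$,
which gives a contribution $O(\sqrt v)$. Finally, $\int_{|x|^2\ge v/2}|x|^2F(dx)\ge v/2$, so that $\rho(t)\ge\rho(2v)\ge c\sqrt v$ in this case.
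\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,a)]
Let $K\ge2$ be a large constant, to be chosen in terms of $d$. Put $T=e^L$ and $R=KL$, and take $L_0\ge2$ so large that $R\le T$ for $L\ge L_0$. The constants $C,C_1,C_2,C_3$ below do not depend on $K$.

\smallskip
{\it Step 1. A good event.}
For integers $0\le j\le T$ let
\[
\nu_j=\min\{k\le n:V_k\ge j\},\qquad\min\varnothing=\infty .
\]
Let $\Omega_0$ be the event that, for all these $j$,
\begin{equation}\label{g1}
H_j^2\le C_1L
\end{equation}
and, whenever $\nu_j<\infty$,
\begin{equation}\label{g2}
|B^{(\nu_j)}_R|\le C_1\sqrt K\,L,\qquad
\max\bigl\{|S_k-S_{\nu_j}|:\nu_j\le k\le n,\ V_k\le V_{\nu_j}+1\bigr\}\le C_1L .
\end{equation}
For large $C_1$, each of these three inequalities fails with probability at most $e^{-3L}$. For the first this is Lemma \ref{osc}. For the second, $\{\nu_j=k\}\in\F_k$, so by \eqref{indep} the vector $B^{(\nu_j)}_R$ is Gaussian with covariance $KL\,\Id$ on $\{\nu_j<\infty\}$. For the third, let $e$ be a coordinate vector or its negative. By \eqref{class}, $\log\E(e^{e\cdot\xi_k/2}\mid\F_{k-1})\le Cv_k$. So we may apply the maximal inequality to the nonnegative supermartingale
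\[
\exp\bigl(e\cdot(S_k-S_{\nu_j})/2-C(V_k-V_{\nu_j})\bigr),\qquad k\ge\nu_j .
\]
Consequently $\PP(\Omega_0^c)\le3(T+1)e^{-3L}\le e^{-L}$. The rest of the proof is a pathwise argument on $\Omega_0$.

If $0\le u\le t\le s$, $t\le T$ and $s-u\le2^{i+1}$, then $u,s\in J_i(\lfloor t\rfloor)$, and so
\begin{equation}\label{W1}
|W(s)-W(u)|\le\omega_i(\lfloor t\rfloor).
\end{equation}
By \eqref{g1}, $\omega_i(j)^2\le C_1L\,4^i/\min\{2^i,T\}$. Taking $t=u$ and $2^i\le s-u<2^{i+1}$, we obtain
\begin{equation}\label{W2}
|W(s)-W(u)|\le CK^{-1/2}(s-u)\qquad\text{for }0\le u\le T,\quad s\ge u+R .
\end{equation}

We shall prove by induction that, for all $m\le n$ with $V_m\le T$,
\begin{equation}\label{ind}
|P_m(t)-W(t)|\le\sqrt K\,L\qquad\text{for all }t\ge V_m+R .
\end{equation}

\smallskip
{\it Step 2. If $V_m\le T$ and \eqref{ind} holds for the indices $0,\dots,m$, then}
\begin{equation}\label{goal}
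|S_m-W(V_m)|\le C_2\sqrt K\,L .
\end{equation}
To see this, put $j=\lfloor V_m\rfloor$ and $k=\nu_j$. Then $k\le m$ and $j\le V_k\le V_m<j+1$. We have
\begin{align*}
S_m-W(V_m)={}&(S_m-S_k)-B^{(k)}_R+\bigl(P_k(V_k+R)-W(V_k+R)\bigr)\\
&+\bigl(W(V_k+R)-W(V_k)\bigr)+\bigl(W(V_k)-W(V_m)\bigr).
\end{align*}
The first two terms are bounded by \eqref{g2}, the third by \eqref{ind}, and the fourth by \eqref{W2}. The last is at most $\omega_0(j)\le\sqrt{C_1L}$ in norm.

\smallskip
{\it Step 3. The induction.}
For $m=0$ there is nothing to prove. Let $V_m\le T$, and suppose that \eqref{ind} holds for all smaller indices. Since $\ell\equiv0$, identity \eqref{tel} becomes
\begin{equation}\label{tel0}
P_m(t)-W(t)=\sum_{k=1}^mD^{(k)}_{t-V_{k-1}} .
\end{equation}
Indices with $v_k=0$ contribute nothing and will be ignored. Almost surely $Z^{(k)}_u/u\to0$ as $u\to\infty$. By Lemma \ref{saddle} and \eqref{aD}, $D_u^{(k)}\to0$. So the continuous function \eqref{tel0} tends to zero at infinity. If \eqref{ind} fails, there is therefore a largest $t\ge V_m+R$ with
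\begin{equation}\label{contra}
|P_m(t)-W(t)|=\sqrt K\,L .
\end{equation}
Fix this $t$. Then $|P_k(s)-W(s)|\le\sqrt K\,L$ for all $k\le m$ and $s\ge t$.

Put $u_k=t-V_{k-1}$. Since $Z^{(k)}_u=P_k(V_{k-1}+u)-S_{k-1}$, Step 2 for the index $k-1$ gives
\begin{equation}\label{Zb}
|Z^{(k)}_u|\le|W(V_{k-1}+u)-W(V_{k-1})|+(1+C_2)\sqrt K\,L,
\qquad k\le m,\quad u\ge u_k .
\end{equation}
Here $u-v_k\ge t-V_k\ge KL$ and $v_k\le e^L$. By \eqref{W2}, the right side of \eqref{Zb} is at most $CK^{-1/2}u$. So for large $K$ both conditions of Lemma \ref{saddle} hold at the point $(u,Z^{(k)}_u)$. From \eqref{aD} and \eqref{tel0} we get
\begin{equation}\label{sum}
|P_m(t)-W(t)|\le C_0\sum_{k=1}^mv_ku_k\int_{u_k}^\infty\frac{u+|Z^{(k)}_u|^2}{u^4}\,du .
\end{equation}

Let $j=\lfloor\min\{t,T\}\rfloor$, and note that $V_{k-1}\le\min\{t,T\}\le V_{k-1}+u$ for $u\ge u_k$. By \eqref{W1} and \eqref{Zb}, the part of the integral over $2^i\le u<2^{i+1}$ is at most
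\[
C\,8^{-i}\bigl(2^i+\omega_i(j)^2+KL^2\bigr).
\]
This part occurs only if $u_k<2^{i+1}$, which forces $2^{i+1}>R$. For such $k$ the disjoint intervals $(V_{k-1},V_k]$ lie in $[t-2^{i+1},t]\cap[0,T]$. Hence
\[
\sum_{k\le m:\ u_k<2^{i+1}}v_ku_k\le2^{i+1}\min\{2^{i+1},T\}\le4^{i+1}w_i .
\]
Substituting into \eqref{sum}, we obtain
\begin{align*}
|P_m(t)-W(t)|
&\le C\sum_{i:\ 2^{i+1}>R}w_i\bigl(1+2^{-i}\omega_i(j)^2+2^{-i}KL^2\bigr)\\
&\le C\bigl(L+H_j^2+KL^2/R\bigr)\le C_3L .
\end{align*}
If $K>C_3^2$, this contradicts \eqref{contra}. Thus \eqref{ind}, and with it \eqref{goal}, holds almost surely on $\Omega_0$ for all $m\le n$ with $V_m\le T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,b)]
We use only \eqref{mart}, \eqref{tel} and the conclusion of Lemma \ref{spread}. These are preserved when all vectors are divided by $y$ and all times by $y^2$. It is therefore enough to prove that
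\begin{equation}\label{bgoal}
\PP\{\Delta_m>q+11\}\le C\Lambda,\qquad\text{where}\quad
\Lambda=\sum_{k=1}^m\E\min\{|\xi_k|^2,|\xi_k|^q\}.
\end{equation}
By \eqref{tel}, $\Delta_m\le\Sigma_1+\Sigma_2$, where
\[
\Sigma_1=\max_{l\le m}\sum_{k\le l}\bigl|D^{(k)}_{V_l-V_{k-1}}\bigr|,\qquad
\Sigma_2=\max_{l\le m}\sum_{k\le l}|\xi_k|\,\one\{V_l-V_{k-1}<|\xi_k|^2\}.
\]
Indices with $v_k=0$ again contribute nothing.

\smallskip
{\it Step 1. The sum $\Sigma_1$.}
The function $\psi(t)=\min\{t^{-3/4},t^{-1-1/q}\}$ is decreasing, satisfies $\psi(2t)\ge\psi(t)/4$, and has integral $q+4$ over $(0,\infty)$. Hence $\sum_{k\le l}v_k\psi(V_l-V_{k-1})\le q+4$ for every $l$, and
\begin{equation}\label{S1}
\Sigma_1\le q+4+\sum_{k\le m}U_k,\qquad
U_k=\sup_{u\ge v_k}\bigl(|D^{(k)}_u|-v_k\psi(u)\bigr)_+ .
\end{equation}
We estimate $\E U_k$ conditionally on $\F_{k-1}$ and drop the index $k$. Put $t_i=2^iv$ for $i\ge0$, and $\gamma(x,t)=\min\{|x|/t,t^{-1/2}\}$. By Lemma \ref{spread}, the supremum of $|D|$ on $[t_i,2t_i]$ equals $G_i\rho(t_i)$, where $\|G_i\|_N\le C(d,N)$ for all $N$. Since $v=d^{-1}\int|x|^2F(dx)$,
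\[
U\le\sum_{i\ge0}\int|x|^2\Bigl(G_i\,\gamma(x,t_i)-\frac{\psi(t_i)}{4d}\Bigr)_+F(dx).
\]
The inequality $(A-b)_+\le A\min\{1,A/b\}^{4q}$, valid for $A\ge0$ and $b>0$, gives
\[
\E U\le C\int|x|^2\sum_{i\ge0}\Gamma(x,t_i)\,F(dx),\qquad
\Gamma=\gamma\min\{1,\gamma/\psi\}^{4q}.
\]
Let $\eps=\min\{1,|x|\}$. We claim that $\sum_i\Gamma(x,t_i)\le C\eps^q$. There are three cases.
\begin{itemize}
\item If $t\le1$, then $\gamma/\psi=\min\{|x|t^{-1/4},t^{1/4}\}\le\eps^{1/4}t^{1/8}$. So $\Gamma\le\eps^qt^{(q-1)/2}$.
\item If $t>1$ and $|x|\ge1$, then $\Gamma\le t^{-1/2}$.
\item If $t>1$ and $0<|x|<1$, put $s=|x|^qt$. Then $\Gamma=|x|^{q+1}\min\{s^{-1},s^3\}$.
\end{itemize}
In each case the sum over a geometric progression with ratio $2$ is at most $C\eps^q$, which proves the claim. Since $|x|^2\eps^q\le\min\{|x|^2,|x|^q\}$, we obtain $\sum_{k\le m}\E U_k\le C\Lambda$. By \eqref{S1} and Markov's inequality,
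\[
\PP\{\Sigma_1>q+5\}\le C\Lambda .
\]

\smallskip
{\it Step 2. The sum $\Sigma_2$.}
The event that $|\xi_k|>1$ for some $k\le m$ has probability at most $\Lambda$. Say that $k$ has type $j\ge0$ if $2^{-j-1}<|\xi_k|\le2^{-j}$. Let $N_{k,j}$ be the number of indices $l$ of type $j$ with $k<l\le m$ and $V_l-V_k\le4^{-j}$. The last condition is $\F_{l-1}$-measurable. By Chebyshev's inequality, the conditional probability that $l$ has type $j$ is at most $4^{j+1}dv_l$. So the compensator of the count $N_{k,j}$ is at most $4d$, and the exponential supermartingale for a sum of indicators gives
\[
\E\bigl(e^{N_{k,j}}\mid\F_k\bigr)\le e^{4d(e-1)} .
\]
Therefore the probability that, for some $j$, some $k\le m$ of type $j$ has $N_{k,j}>2^{j/2}$ is at most
\[
C\sum_{k\le m}\sum_{j\ge0}\exp(-2^{j/2})\,\PP\{k\text{ has type }j\}\le C\Lambda .
\]

Suppose that neither of these two events occurs. Fix $l$ and $j$, and consider the indices of type $j$ which contribute to the $l$th sum in $\Sigma_2$. If $k$ is the first of them, all the others are counted by $N_{k,j}$. So there are at most $1+2^{j/2}$ of them, and
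\[
\Sigma_2\le\sum_{j\ge0}2^{-j}(1+2^{j/2})<6 .
\]
Together with Step 1, this proves \eqref{bgoal}.
\end{proof}

\section{Proofs of Theorems \ref{t1}--\ref{t4}}\label{s4}

\noindent{\it Common part of the proofs of Theorems \ref{t1} and \ref{t2}.}
For Theorem \ref{t1} we may take $\tau=1$ by scaling, and we use $\ell\equiv0$. For Theorem \ref{t2} we use $\ell(x)=|x|^2$. Let $W^{[n]}$ be the Brownian motion given by the backward scheme with $n$ steps. The pairs
\[
\bigl((\xi_k,v_k)_{k\ge1},\,W^{[n]}\bigr)
\]
take values in the Polish space $(\R^d\times[0,\infty))^{\mathbf N}\times C([0,\infty),\R^d)$. Their two marginal distributions do not depend on $n$. So their laws are tight, and a subsequence converges weakly to a law with the same marginals. By the transfer theorem (Kallenberg 2002, Theorem 6.10), the limit is the law of $((\xi_k,v_k)_{k\ge1},W)$, where $W$ is a measurable function of $(\xi_k,v_k)_{k\ge1}$ and of an independent uniform variable.

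For $m\ge1$, $y>0$ and $0<T\le\infty$, the set
\[
\bigl\{\text{there is }k\le m\text{ with }V_k<T\text{ and }|S_k-W(V_k)|>y\bigr\}
\]
is open. Its probability under the limit law is thus at most the lower limit of its probabilities along the subsequence. So the bounds of Theorem \ref{main} for these sets hold for $W$.

\begin{proof}[End of the proof of Theorem \ref{t1}]
Given $T,x\ge0$, take $L=L_0+\log(1+T)+x$, so that $T<e^L$. Letting $m\to\infty$, we obtain from Theorem \ref{main}\,a)
\[
\PP\bigl\{\Delta(T)>C(\log(2+T)+x)\bigr\}\le e^{-x}.
\]
Hence $\E\exp(\Delta(T)/(2C))\le2(2+T)^{1/2}\le(2+T)^{3/2}$. Jensen's inequality gives \eqref{exp} with $c=1/(3C)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t2}]
Inequality \eqref{trunc} follows from Theorem \ref{main}\,b) and the common part with $T=\infty$. To obtain \eqref{Lp}, take $q=p+1$, multiply by $py^{p-1}$ and use
\[
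\int_0^\infty y^{p-1}\min\Bigl\{\frac{|x|^2}{y^2},\frac{|x|^{p+1}}{y^{p+1}}\Bigr\}dy
=\frac{p-1}{p-2}\,|x|^p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
a) By \eqref{exp},
\[
\PP\{c\,\Delta(2^j)>2\tau\log2^j\}\le4^{-j}(2+2^j/\tau^2).
\]
The sum over $j$ is finite. Apply the Borel--Cantelli lemma and the monotonicity of $\Delta(T)$.

b) Use \eqref{trunc} with $q=p+1$, $n=2^j$ and $y=\eps2^{j/p}$. Since
\[
\sum_{j\ge0}2^j\min\bigl\{|x|^22^{-2j/p},\ |x|^{p+1}2^{-j(p+1)/p}\bigr\}\le C|x|^p,
\]
we get $\sum_j\PP\{\Delta_{2^j}>\eps2^{j/p}\}\le C\eps^{-p}\,\E|\xi_1|^p<\infty$ for every $\eps>0$. We conclude in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Here the constants may depend on $b$, $\sigma$ and $p$, and we may assume $p\ge2$. Put $h=1/n$ and introduce the Lamperti transform and the corresponding drift,
\[
\Psi(x)=\int_0^x\frac{dy}{\sigma(y)},\qquad
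\mu=\Bigl(\frac b\sigma-\frac{\sigma'}2\Bigr)\circ\Psi^{-1}.
\]
Both $\Psi$ and $\Psi^{-1}$ are Lipschitz, and $\mu$ is bounded together with two derivatives. Define
\[
g_k=\frac{\overline W_{t_k}-\overline W_{t_{k-1}}}{\sqrt h},\qquad
\eps_k=-\frac{\sqrt h}2\,\sigma'(Y_{t_{k-1}}),\qquad
\xi_k=\sqrt h\;\frac{g_k+\eps_k(g_k^2-1)}{\sqrt{1+2\eps_k^2}} .
\]
In the filtration generated by the $g_k$, the $\xi_k$ satisfy \eqref{mart} with $v_k=h$. For a standard normal $g$,
\[
\log\E e^{z(g+\eps(g^2-1))}=-\eps z-\frac12\log(1-2\eps z)+\frac{z^2}{2(1-2\eps z)} .
\]
The third derivative is $8\eps^3(1-2\eps z)^{-3}+6\eps(1-2\eps z)^{-4}$. For $|\eps z|\le1/4$ its modulus is at most $96|\eps|(1+2\eps^2)$. Hence $F_k\in\A_1(Ch)$. By Theorem \ref{t1}, there is a Brownian motion $W$ with
\begin{equation}\label{eul}
\Bigl\|\max_{k\le n}|S_k-W(t_k)|\Bigr\|_p\le Ch\log n .
\end{equation}
By its construction, $W$ is a function of the $g_k$ and of an independent uniform variable. It is therefore independent of the bridges of $\overline W$ over the intervals $[t_{k-1},t_k]$. Replace the bridges of $W$ over these intervals by those of $\overline W$. The result, still denoted by $W$, is a Brownian motion and satisfies \eqref{eul}.

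Let $dU_t=\mu(U_t)\,dt+dW_t$ with $U_0=\Psi(x_0)$. By It\^o's formula, $X=\Psi^{-1}(U)$ solves the original equation. Put $\overline U=\Psi(Y)$ and write
\begin{align*}
\overline U_{t_k}-\overline U_{t_{k-1}}&=h\mu(\overline U_{t_{k-1}})+\xi_k+\overline r_k,\\
U_{t_k}-U_{t_{k-1}}&=h\mu(U_{t_{k-1}})+W(t_k)-W(t_{k-1})+r_k .
\end{align*}
Each remainder is the sum of a martingale difference, in the filtration of its own process, with $L^p$ norm at most $Ch^{3/2}$, and a term with $L^p$ norm at most $Ch^2$. For $r_k$ this follows from It\^o's formula for $\mu(U)$. For $\overline r_k$ it follows from Taylor's formula for $\Psi$ with a fourth order remainder. Indeed, the terms of order $h^{3/2}$ are odd in $g_k$, and the normalization in $\xi_k$ adds a centered term of order $h^{3/2}$.

By Burkholder's inequality, the maximal partial sums of both remainders have $L^p$ norm at most $Ch$. The discrete Gronwall lemma, applied pathwise, and \eqref{eul} give
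\[
\Bigl\|\max_{k\le n}|U_{t_k}-\overline U_{t_k}|\Bigr\|_p\le Ch\log n .
\]

It remains to consider times between grid points. On $[t_{k-1},t_k]$, the difference between $U$ and its linear interpolant equals the common bridge up to an error $Ch$. For $\overline U$ the same holds with an error $C(h+\eta_k^2)$, where $\eta_k$ is the oscillation of $\overline W$ on this interval. Since $\|\max_k\eta_k^2\|_p\le Ch\log n$ and $\Psi^{-1}$ is Lipschitz, the theorem follows.
\end{proof}

\section*{References}
\begin{enumerate}

\item Alfonsi, A., Jourdain, B. and Kohatsu-Higa, A. (2014). Pathwise optimal transport bounds between a one-dimensional diffusion and its Euler scheme, {\it Ann. Appl. Probab.}, {\bf 24}, 1049--1080.

\item B\'artfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation, {\it Studia Sci. Math. Hungar.}, {\bf 1}, 161--168.

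\item Berkes, I., Liu, W. and Wu, W. B. (2014). Koml\'os--Major--Tusn\'ady approximation under dependence, {\it Ann. Probab.}, {\bf 42}, 794--817.

\item Bolthausen, E. (1982). Exact convergence rates in some martingale central limit theorems, {\it Ann. Probab.}, {\bf 10}, 672--688.

\item Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space, {\it Invent. Math.}, {\bf 30}, 207--216.

\item Breiman, L. (1967). On the tail behavior of sums of independent random variables, {\it Z. Wahrsch. verw. Geb.}, {\bf 9}, 20--25.

\item Cl\'ement, E. and Gloter, A. (2017). An application of the KMT construction to the pathwise weak error in the Euler approximation of one-dimensional diffusion process with linear diffusion coefficient, {\it Ann. Appl. Probab.}, {\bf 27}, 2419--2454.

\item Courbot, B. (1999). Rates of convergence in the functional CLT for martingales, {\it C. R. Acad. Sci. Paris, S\'er. I}, {\bf 328}, 509--513.

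\item Cuny, C., Dedecker, J., Korepanov, A. and Merlev\`ede, F. (2020). Rates in almost sure invariance principle for quickly mixing dynamical systems, {\it Stoch. Dyn.}, {\bf 20}; arXiv:1811.09094.

\item Einmahl, U. (1989). Extensions of results of Koml\'os, Major and Tusn\'ady to the multivariate case, {\it J. Multivar. Anal.}, {\bf 28}, 20--68.

\item Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding, {\it Ann. Probab.}, {\bf 48}, 2494--2524.

\item F\"ollmer, H. (1985). An entropy approach to the time reversal of diffusion processes, In: {\it Lecture Notes in Control and Inform. Sci.}, {\bf 69}, 156--163, Berlin: Springer.

\item Fujisaki, M., Kallianpur, G. and Kunita, H. (1972). Stochastic differential equations for the non linear filtering problem, {\it Osaka J. Math.}, {\bf 9}, 19--40.

\item G\"otze, F. and Zaitsev, A. Yu. (2001). Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions, In: {\it Asymptotic Methods in Probability and Statistics with Applications}, 101--132, Boston: Birkh\"auser; posted on arXiv in February 2014.

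\item G\"otze, F. and Zaitsev, A. Yu. (2008). Bounds for the rate of strong approximation in the multidimensional invariance principle, {\it Teor. Veroyatn. Primen.}, {\bf 53}, 100--123.

\item Kallenberg, O. (2002). {\it Foundations of Modern Probability}, 2nd ed., New York: Springer.

\item Kiefer, J. (1969). On the deviations in the Skorokhod--Strassen approximation scheme, {\it Z. Wahrsch. verw. Geb.}, {\bf 13}, 321--332.

\item Koml\'os, J., Major, P. and Tusn\'ady, G. (1975, 1976). An approximation of partial sums of independent RV's and the sample DF. I; II, {\it Z. Wahrsch. verw. Geb.}, {\bf 32}, 111--131; {\bf 34}, 33--58.

\item Major, P. (1976). The approximation of partial sums of independent RV's, {\it Z. Wahrsch. verw. Geb.}, {\bf 35}, 213--220.

\item Merlev\`ede, F. and Rio, E. (2015). Strong approximation for additive functionals of geometrically ergodic Markov chains, {\it Electron. J. Probab.}, {\bf 20}, no. 14.

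\item Sakhanenko, A. I. (1984). Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed, {\it Trudy Inst. Mat. SO AN SSSR}, {\bf 3}, 4--49 (in Russian).

\item Sakhanenko, A. I. (1985). Estimates in the invariance principle, {\it Trudy Inst. Mat. SO AN SSSR}, {\bf 5}, 27--44 (in Russian).

\item Sakhanenko, A. I. (2006). Estimates in the invariance principle in terms of truncated power moments, {\it Siberian Math. J.}, {\bf 47}, 1113--1127.

\item Strassen, V. (1967). Almost sure behavior of sums of independent random variables and martingales, In: {\it Proc. Fifth Berkeley Symp. Math. Statist. Probab.}, Vol. II, Part 1, 315--343.

\item Zaitsev, A. Yu. (1986). Estimates of the L\'evy--Prokhorov distance in the multivariate central limit theorem for random variables with finite exponential moments, {\it Theor. Probab. Appl.}, {\bf 31}, 203--220.

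\item Zaitsev, A. Yu. (1998). Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments, {\it ESAIM: Probab. Statist.}, {\bf 2}, 41--108.

\end{enumerate}

\end{document}
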